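# The KPZ equation for weakly asymmetric non-gradient exclusion processes in one-dimensional crystal lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weak KPZ universality for speed-change exclusion processes in one-dimensional crystal lattices. The process is an arbitrary finite-range perturbation, of size $N^{-1/2}$, of a non-degenerate finite-range exchange dynamics reversible for the Bernoulli measures. No gradient condition, integrability, attractiveness or knowledge of the invariant measures is assumed. The density fluctuations converge to the stochastic Burgers equation, with coefficients given by a harmonic form on the configuration space. The main step constructs a measure which is invariant, up to a vanishing error in total variation, over the whole diffusive time scale.

## 1. Introduction

The aim of this paper is to derive the KPZ equation from generic weakly asymmetric exclusion processes.

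Tanaka [T] proved the hydrodynamic limit for simple exclusion in a crystal lattice under a gradient field of order $1/N$, and expressed the limit through a harmonic realization of the lattice. Non-gradient interactions and constant driving fields lie outside his setting. We allow both, for one-dimensional lattices, and raise the field to order $N^{-1/2}$. At this strength the weak universality conjecture predicts that the height fluctuations follow the KPZ equation, or equivalently that the density fluctuations follow the stochastic Burgers equation.

The obstacle is the invariant measure. A non-gradient dynamics driven around a ring no longer preserves its equilibrium measures, and its stationary state is unknown [KLS]. Over a diffusive time it produces entropy of order $N^2$. Varadhan's local corrector reduces this to $o(N^2)$, whereas fluctuation theory needs order one. We reduce it to $o(1)$.

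Let us outline the proof. First, we solve the Poisson equation of the reversible dynamics, modulo translations, by functions of range $m$ with error $m^{-9/2+o(1)}$. This follows from qualitative homogenization and an iteration over scales. Second, we expand the logarithm of the stationary density to third order in the field. The expansion closes at a range slightly above $N^{1/3}$. The exponent $9/2$ is exactly borderline here, and we need a polynomial cancellation in the second-order term. We obtain an explicit measure $\nu$ and a $\nu$-stationary process whose law is close to that of the given one. Third, we prove a second-order replacement theorem under $\nu$ and identify the limit as an energy solution.

We now mention related works. Bertini and Giacomin [BG] treated simple exclusion by the microscopic Cole–Hopf transform. That method was extended to further exclusion processes in [DT], [CT] and [Y]. The last of these adds a configuration-dependent drift to the integrable model. Hairer and Quastel [HQ] proved universality for a class of continuum equations. Gonçalves and Jara [GJ], and [GJS], treated gradient systems with explicit invariant measures. Their limits are energy solutions [GJ, GuJ], whose uniqueness is due to Gubinelli and Perkowski [GP]. For non-gradient exclusion, the known results include the hydrodynamic limit [V, Q, FUY], its convergence rate [FGW], and Gaussian equilibrium fluctuations [F]. To our knowledge, the theorem below is the first KPZ limit for general non-gradient exclusion processes, even on $\mathbb Z$.

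Several ideas are borrowed. The iteration over scales follows Avellaneda and Lin [AL], and the localization estimate follows [JLQY]. Reference measures with local corrections appear in [EMY, FUY]. Bounds graded by degree appear in [SVY]. Lemma 8.3 is a periodic version of Varadhan's theorem on closed forms (see also [BS]), and the multiscale replacement follows [GJ].

The paper is organized as follows. Section 2 introduces the lattice and the harmonic form, and Section 3 states the main theorem. Section 4 solves the Poisson equation, and Section 5 constructs $\nu$. Section 6 proves the replacement theorem, and Section 7 completes the proof. Appendix A proves four lemmas on the reversible dynamics. Appendix B states the uniqueness result we use.

*Asymptotic notation.* We write $A\prec A'$ if $A\le C_\kappa m^\kappa A'$ for every $\kappa>0$. Here $m$ is the current scale, and it is replaced by $N$ from Section 5.3 on. A bound in $L^p$ is asserted for every finite $p\ge2$, with constants depending on $p$. A quantity is *negligible* if it is $O(m^{-K})$ in every $L^p$ for every $K$.

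## 2. The crystal lattice and the harmonic form

### 2.1. Crystal lattices

Let $X=(V,E)$ be a connected, locally finite graph with a free $\mathbb Z$-action whose quotient has $r<\infty$ vertices. Ladders and nanotubes are examples. Label $V$ by $\mathbb Z$ so that the generator acts by $x\mapsto x+r$. Let $\tau$ denote its action on functions, so $\tau\eta_x=\eta_{x+r}$. Edges are unordered pairs, and $E^0$ is a set of representatives of their orbits.

For $\eta\in\{0,1\}^{\mathbb Z}$ and a pair $b$, let $\eta^b$ be obtained by exchanging the two values on $b$. Put $\nabla_bf=f(\eta^b)-f(\eta)$. Fix a periodic family $(c_b)_{b\in E}$ of strictly positive local functions with $\nabla_bc_b=0$, and set
$$S=\sum_{b\in E}c_b\nabla_b,\qquad P_t=e^{tS},\qquad \mathcal E(f)=-\langle f,Sf\rangle .$$
The Bernoulli measures $\mu_\rho$ are reversible. Fix $\rho\in(0,1)$ and write $\mu=\mu_\rho$ and $\chi=\rho(1-\rho)$. Norms and inner products refer to $\mu$.

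Each transposition $(x,x+1)$ is a product of boundedly many nearby edge transpositions, and conversely. Hence $\mathcal E$ is comparable to $\mathcal E_{\mathbb Z}$, where $\mathcal E_B(f)=\sum_{x,x+1\in B}\|\nabla_{x,x+1}f\|_2^2$.

### 2.2. Local functions

All lengths are multiples of $r$. Put $B_L=[-L,L)$. A function has *range* $L$ if it depends only on $B_L$. Let $E_L$ be conditional expectation given the configuration in $B_L$, and $\Pi_L$ conditional expectation given the number of particles in $B_L$.

Put $\xi_x=(\eta_x-\rho)/\sqrt\chi$, and let $\xi^B$ be its average over $B$. Expand $f=\sum_A\hat f(A)\prod_{x\in A}\xi_x$. Let $Q_n$ project onto degrees $|A|\le n$, and set $\alpha_n(f)=\sum_{|A|=n}\hat f(A)$. For $f$ of range $m$,
$$\mu_{\rho+s}(f)=\sum_n\alpha_n(f)(s/\sqrt\chi)^n,\qquad |\alpha_n(f)|\le(2m)^{n/2}\|f\|_2 .\tag{2.1}$$
Since $\|\Pi_Lf\|_2^2=\sum_n\alpha_n(f)^2/\binom{2L}n$ for $L\ge m$, we have
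$$\|\Pi_Lf\|_2\le (m/L)^{k/2}\|f\|_2\quad\text{if }\alpha_0(f)=\dots=\alpha_{k-1}(f)=0.\tag{2.2}$$
Let $\mathcal C_0$ be the space of local functions with all $\alpha_n$ zero. Write $f\equiv f'$ if $f-f'=(\tau-1)h$ with $h$ local.

A *flow* is a family $\theta=(\theta_b)_{b\in E}$ with $\theta_b(\eta^b)=-\theta_b(\eta)$. Its divergence is $\operatorname{div}\theta=\sum_b\theta_b$, so that $\langle\operatorname{div}\theta,F\rangle=-\frac12\sum_b\langle\theta_b,\nabla_bF\rangle$.

We use three standard facts.

**(F1)** We have $\|\nabla_{x,y}f\|_2^2\le C|x-y|\mathcal E_{[x,y]}(f)$. Simple exclusion on an interval of length $n$ has spectral gap at least $cn^{-2}$ at every particle number [Q].

**(F2)** Each $w\in\mathcal C_0$ of range $n$ is the divergence of a flow of range $n+C$ satisfying
$$\sum_b\|\theta_b\|_2^2\le Cn^2\|w\|_2^2,\qquad \|\theta_b\|_p\le C_pn^2\|w\|_p.$$
Indeed, solve the Poisson equation for simple exclusion on $B_n$, use the gap and interpolation, and reroute along edges of $X$.

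**(F3)** A sum of $k$ consecutive translates of a centered function $f$ of range $n$, with bounded coefficients, has $L^p$ norm at most $C_p\sqrt{kn}\,\|f\|_p$.

We also use Hölder's inequality and interpolation in the following form. If $\|f\|_4\le m^C$ and $\|f'\|_p\prec A$ for all $p$, then $\|ff'\|_2\prec A(\|f\|_2+m^{-K})$ for every $K$. The resulting negligible terms are omitted.

### 2.3. Harmonic forms

A *form* is a periodic flow in $L^2$. The inner product of forms is $(\omega,\omega')=\sum_{b\in E^0}\langle\omega_b,\omega'_b\rangle$. Define
$$\mathbf v_b=\nabla_b\sum_xx\eta_x,\qquad (df)_b=\nabla_b\sum_{z\in\mathbb Z}\tau^zf\quad(f\text{ local}).$$
The *harmonic form* $\omega^*$ minimizes $(c\omega,\omega)$ over the closure of $\{\mathbf v+df\}$. The conductivity and the diffusion coefficient are
$$\sigma(\rho)=\frac1{2r}(c\omega^*,\omega^*),\qquad D=\sigma/\chi .$$
Both are positive; see the proof of Lemma 8.3.

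*Example.* If the $c_b$ do not depend on $\eta$, then $\omega^*_b=\nabla_b\sum_x\Phi(x)\eta_x$. Here $\Phi$ is the periodic harmonic map with $\Phi(x+r)=\Phi(x)+r$. Then $D=r^{-1}\sum_{\{x,y\}\in E^0}c_{xy}(\Phi(y)-\Phi(x))^2$, which is the coefficient in [T].

## 3. Scaling limit for exclusion processes

Let $c^\epsilon_b=c_b+\epsilon a_b+O(\epsilon^2)$ be any periodic family of local rates, of fixed range and smooth in $\epsilon\in[0,1]$. Take $N\in r\mathbb N$ and $\epsilon=N^{-1/2}$. On the quotient graph with vertex set $\mathbb Z/N\mathbb Z$, let $\eta(t)$ have generator $N^2\mathcal L$, where $\mathcal L=\sum_bc_b^\epsilon\nabla_b$.

Define the response current by
$$J(\rho)=\frac1r\sum_{b\in E^0}\mu_\rho(a_b\,\omega^*_b),$$
with $\omega^*$ taken at density $\rho$. Lemma 5.2 shows that $J(\rho+s)=J(\rho)+J's+\lambda s^2+o(s^2)$ for some constants $J'$ and $\lambda$.

Given a velocity $v_N$, define the fluctuation field on $\mathbb T=\mathbb R/\mathbb Z$ by
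$$Y^N_t(\phi)=N^{-1/2}\sum_x\phi(x/N-v_Nt)\,(\eta_x(t)-\rho).$$

**Theorem 3.1.** *There are deterministic velocities $v_N=\sqrt N(J'+o(1))$ with the following property. Suppose that the initial laws have bounded relative entropy with respect to $\mu_\rho$, and that $Y_0^N$ converges in law. Then, for every $T$, $Y^N$ converges in law in $D([0,T],\mathcal D'(\mathbb T))$ to the Cole–Hopf solution of*
$$\partial_tY=D\,\partial_x^2Y-\lambda\,\partial_x(Y^2)+\sqrt{2\sigma}\,\partial_x\dot W\tag{3.1}$$
*started from that limit. Here $\dot W$ is a space-time white noise independent of $Y_0$.*

*Examples.*

1. For a constant field, $c_b^\epsilon=c_b\exp(\epsilon\mathsf E\mathbf v_b/2)$, we get $J=\mathsf E\sigma$. The nonlinearity is $\mathsf E$ times the second Taylor coefficient of the conductivity. This covers the non-gradient rates $c_{x,x+1}=1+\beta\eta_{x-1}\eta_{x+2}$ on $\mathbb Z$, for every $\beta>-1$.

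2. Let particles jump from $x$ to $y$ at rate $c_{xy}+\epsilon p(x,y)$, with periodic constants. Then $\lambda=-r^{-1}\sum_{\{x,y\}\in E^0}(p(x,y)-p(y,x))(\Phi(y)-\Phi(x))$.

*Remark.* We identify $v_N$ only to leading order. We do not treat dynamics whose equilibrium measures at $\epsilon=0$ are not product measures.

## 4. The Poisson equation

### 4.1. The one-step estimate

Put
$$\|f\|_{p,\ell}=\|f\|_p+\sup_Le^{\sqrt{L/\ell}}\|f-E_Lf\|_p.$$
Decompose $f$ into successive increments of $E_Lf$. This shows that $\alpha_n$ extends to such functions, with $|\alpha_n(f)|\le C_n\ell^{n/2}\|f\|_{2,\ell}$, and that $\alpha_n(Sf)=0$. Together with Lemma 8.1, it follows that $P_t$ preserves every $\alpha_n$. So does $\tau$.

**Lemma 4.1.** *For each $M,\ell$ there are linear maps $q\mapsto g,h,q'$ such that $q+Sg=(\tau-1)h+q'$ and the following holds. Given $p\ge2$ and $\kappa>0$, if $M\ge M_0(p,\kappa)$ and $\ell\ge\ell_0(M,p,\kappa)$, then*
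$$\|q'\|_{p,M\ell}\le M^{-9/2+\kappa}\|q\|_{p,\ell}+M\sum_{n\le8}\ell^{-n/2}|\alpha_n(q)|,\tag{4.1}$$
$$(M\ell)^{-2}\|g\|_{p,M\ell}+\|Sg\|_p+\ell^{-1}\|h\|_{p,M\ell}\le C_p\|q\|_{p,\ell}.$$

*Proof.* Normalize $\|q\|_{p,\ell}=1$. We use the embedding $\iota$ into white noise space and the Gaussian semigroup $\bar P_t$ of Lemma 8.4.

*Correction of moments.* Let $f_n(k_1,\dots,k_n)$ be the Fourier transform of the $n$-th kernel of $\iota q$. It is smooth and symmetric, with bounded derivatives. Moreover $f_n(0)$ is a constant multiple of $\ell^{-n/2}\alpha_n(q)$.

For $1\le n\le8$ put $j_n=\lceil(9-n)/2\rceil$. The Taylor polynomial of $f_n-f_n(0)$ of degree less than $j_n$ lies in the ideal generated by $\sum k_i$ and $\sum k_i^2$. For $n\le2$ this holds for every symmetric polynomial without constant term. For $n\ge3$ the degree is at most two.

We can therefore choose $\bar g,\bar h$, linearly in $q$, such that the transformed kernels of
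$$\iota q-(\bar P_1-1)\bar g-(\bar\tau-1)\bar h$$
equal $f_n(0)+O(|k|^{j_n})$ for $1\le n\le8$. Here $\bar\tau$ is translation by one. The functions $\bar g,\bar h$ belong to a fixed finite-dimensional space, with smooth kernels supported in $[-1,1]^n$.

Put $t=(M\ell)^2$ and
$$\tilde q=q-(P_{\ell^2}-1)\iota^*\bar g-(\tau^{\ell/r}-1)\iota^*\bar h,\qquad q'=P_t\tilde q .$$
The required identity holds with
$$g=\int_0^tP_s\tilde q\,ds-\int_0^{\ell^2}P_s\iota^*\bar g\,ds,\qquad h=\sum_{0\le j<\ell/r}\tau^j\iota^*\bar h .$$
All $L^p$ norms are equivalent on polynomials of bounded degree, by Bonami's inequality. Hence Lemma 8.1 gives $\|\tilde q\|_{p,4\ell}\le C_p$ and the bounds on $g$, $Sg$ and $h$.

*The $L^2$ bound.* The operator $\bar P_{M^2}$ multiplies transformed kernels by $e^{-DM^2|k|^2}$. A term $O(|k|^j)$ in degree $n$ thus contributes $O(M^{-n/2-j})$ to the norm. On degree $n$ functions supported in $[-R,R]$, this operator has norm at most $(CR/M)^{n/2}$. Sum over $R$ using the tail of $\tilde q$, and apply Lemma 8.4. For large $\ell$ we obtain
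$$\|q'\|_2\le CM^{-9/2}+C\sum_{n\le8}\ell^{-n/2}|\alpha_n(q)|.$$

*The $L^p$ bound.* Take $R=\lceil\sqrt M\rceil$. By Lemma 8.4, the operator $(1-Q_n)P_tE_{R\ell}$ has $L^2$ norm at most $C_nM^{-n/4}$ for large $\ell$. Its norm on $L^{2p}$ is at most $C_{n,p}$. By interpolation, its norm on $L^p$ is at most $C_pM^{-5}$ once $n=n(p)$ is large. Therefore
$$\|q'\|_p\le C_p\|q'\|_2+C_pM^{-5}.$$

*The tail.* Lemma 8.1 gives $\|q'-E_Lq'\|_p\le C_p(e^{-\sqrt{L/(8\ell)}}+e^{-c_pL/(M\ell)})$. Use this when $L/(M\ell)\ge(\log M)^{3/2}$. For smaller $L$ the weight in $\|\cdot\|_{p,M\ell}$ is $M^{o(1)}$, and the $L^p$ bound suffices. This proves (4.1). ∎

### 4.2. Iteration

Let $m$ run through $r,2r,4r,\dots$, and write $f_{\le m}$ for partial sums. Put
$$\|q\|_{*,m}=\sup\{\langle F,q\rangle:\ \|F\|_2^2+m^2\mathcal E(F)\le1\}.$$

**Proposition 4.1.** *Let $1<A\le9/2$ and $A'\le A$. Let $q_m$ have range $\prec m$, and suppose that*
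$$\|q_m\|_{*,m}\prec m^{-A},\qquad\|q_m\|_p\prec m^{-A'},\qquad\sum_m\alpha_n(q_m)=0\quad(n<2A).$$
*Then there are $g_m,h_m,e_m$ of range $\prec m$ such that*
$$q_{\le m}+Sg_{\le m}=(\tau-1)h_m+e_m$$
*and*
$$\|e_m\|_2+\|q_m+Sg_m\|_2+m^{-2}\|g_m\|_2+m^{-1}\mathcal E(g_m)^{1/2}\prec m^{-A},$$
$$\|e_m\|_p+m^{-2}\|g_m\|_p\prec m^{-A'},\qquad\|h_m\|_2\prec1 .$$
*In particular, $\|dg_m\|_2\prec m^{3/2-A}$ and $\|dg_m\|_p\prec m^{3-A'}$.*

*Proof.* First include $\int_0^{m^2}P_sq_m\,ds$ in $g_m$. By the spectral theorem and $L^p$ contraction, this term satisfies the stated bounds. It replaces $q_m$ by $q'_m=P_{m^2}q_m$, and $\|q'_m\|_2\prec m^{-A}$.

Choose dyadic scales $\ell_{k+1}=M_k\ell_k$, with $M_k\to\infty$ so slowly that $M_k=\ell_k^{o(1)}$ and, for every $p,\kappa$, Lemma 4.1 applies for all large $k$. Assign $q'_m$ to the first scale $\ell_k$ exceeding both $m$ and the range of $q_m$. Then $\ell_k\prec m$, and Lemma 8.1 gives
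$$\|q'_m\|_{2,\ell_k}\prec m^{-A},\qquad\|q'_m\|_{p,\ell_k}\prec m^{-A'}.$$

Define residuals $R_k$ recursively. To get $R_{k+1}$, apply the map $q\mapsto q'$ of Lemma 4.1 to $R_k$, and add the sources assigned to $\ell_{k+1}$. Include the function $g$ of this step in $g_{\ell_{k+1}}$.

The number $\alpha_n(R_k)$ is the sum of $\alpha_n(q_m)$ over the sources introduced so far, and $|\alpha_n(q_m)|\prec m^{n/2-A}$. For $n\ge2A$ bound this sum directly. For $n<2A$ bound the complementary sum. In both cases $|\alpha_n(R_k)|\prec\ell_k^{n/2-A}$. Iterating (4.1) gives
$$\|R_k\|_{2,\ell_k}\prec\ell_k^{-A},\qquad\|R_k\|_{p,\ell_k}\prec\ell_k^{-A'}.$$

Let $e_m$ be the last residual with $\ell_k\le m$, plus the sources of index at most $m$ not yet introduced. Let $h_m$ be the sum of the functions $h$ so far. The identity and the bounds follow, using $\mathcal E(g)\le\|g\|_2\|Sg\|_2$.

Finally, apply $E_L$ with $L\asymp m(\log m)^3$ to $g_{\le m}$ and $h_m$, and define $e_m$ by the identity. By the tail bounds, all these functions and their images under $S$ change negligibly. ∎

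## 5. An almost invariant measure

### 5.1. The expansion

Write $a^*_b(\eta)=a_b(\eta^b)$. On a torus, the adjoint of $\mathcal L$ in $L^2(\mu)$ satisfies
$$\mathcal L^*e^G=e^G\sum_b\mathcal V_b,\qquad\mathcal V_b=c_b^\epsilon(\eta^b)e^{\nabla_bG}-c_b^\epsilon(\eta).\tag{5.1}$$
The family $e^G\mathcal V_b$ is a flow.

Take $G=\sum_k\epsilon^k\sum_z\tau^zg^{(k)}$ and put $\omega^{(k)}=dg^{(k)}$. Modulo $\equiv$, the coefficient of $\epsilon^k$ in $\sum_{b\in E^0}\mathcal V_b$ is $Sg^{(k)}+q^{(k)}$. With sums over $E^0$,
$$q^{(1)}=\sum(a^*-a),\qquad q^{(2)}=\sum\Big(a^*\omega^{(1)}+\frac c2(\omega^{(1)})^2\Big)+\text{a fixed local function},$$
$$q^{(3)}=\sum(a^*+c\omega^{(1)})\omega^{(2)}+\text{a polynomial in }\omega^{(1)}\text{ with fixed local coefficients}.$$
We solve these three equations successively. The source $q^{(k)}_{\le m}$ is computed from the partial sums $g^{(j)}_{\le m}$, $j<k$.

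Since $q^{(1)}\in\mathcal C_0$, Proposition 4.1 applies with $A=A'=9/2$. It gives $g^{(1)}_m$ and $e^{(1)}_m\in\mathcal C_0$ with
$$\|\omega_m^{(1)}\|_2\prec m^{-3},\qquad\|\omega_m^{(1)}\|_p\prec m^{-3/2}.\tag{5.2}$$

For $m>r$, the increment of $q^{(2)}$ is equivalent to
$$q_m=\sum_{b\in E}\Big(a_b^*+c_b\,d\big(g^{(1)}_{<m}+\tfrac12g^{(1)}_m\big)_b\Big)\nabla_bg_m^{(1)}.$$
Clearly $\|q_m\|_p\prec m^{-3/2}$. The direct $L^2$ bound is $m^{-3}$, which is just insufficient. The next lemma improves it.

**Lemma 5.1.** $\|q_m\|_{*,m}\prec m^{-10/3}$.

*Proof.* Write $g=g_m^{(1)}$, so that $\|Sg\|_2\prec m^{-9/2}$ and $\mathcal E(g)^{1/2}\prec m^{-7/2}$. Let $\|F\|_2^2+m^2\mathcal E(F)\le1$. Replace $F$ by $E_LF$, where $L\prec m$ covers all the supports below.

Let $D_x$ multiply by $\xi_x$ and then integrate over $\eta_x$. By Lemma 8.2,
$$\sum_x\|D_xF\|_2^2\prec1,\qquad\mathcal E(F)\prec m^{-2},\qquad\sum_x\|D_xg\|_2^2\prec m^{-5}.\tag{5.3}$$
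Take $n\asymp m^{1/9}$ and $f=g^{(1)}_{\le n}$. Define
$$U_b=1_{\{b\in E^0\}}a_b^*+\tfrac12c_b\nabla_bf.$$
Then
$$q_m=\sum_bc_b\nabla_b\Psi\,\nabla_bg+\sum_z\sum_b(\tau^zU)_b\nabla_bg .$$
Here $\Psi$ is a sum of $\prec m$ translates of $g^{(1)}_{<m}+\frac12g-\frac12f$, so $\|\Psi\|_p\prec m$.

By the discrete Leibniz rule, the pairing of the first sum with $F$ equals
$$-2\langle F\Psi,Sg\rangle-\tfrac12\sum_b\mu\big(c_b(\Psi(\eta)+\Psi(\eta^b))\nabla_bF\,\nabla_bg\big).$$
This is $\prec m^{-7/2}$.

For the second sum, write $h=h^{(1)}_n$ and $e=e^{(1)}_n$, and subtract a constant so that $\mu(h)=0$. Choose an interval $I$ of length $\prec n$ containing the supports of $U,h,\tau h,e$ well inside it. Let $F_z$ be $F$ with the variables in $I+rz$ integrated out. By the Efron–Stein inequality and (5.3), $\sum_z\|F-F_z\|_2^2\prec n$. Replacing $F$ by $F_z$ in the $z$-th term therefore costs $\prec n^{3/2}m^{-7/2}$.

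We have
$$\sum_b\nabla_bU_b=-q^{(1)}-Sf=-(\tau-1)h-e.$$
So it remains to bound $\sum_z\langle F_zg,\tau^ze\rangle$ and $\sum_z\langle F_zg,\tau^z(\tau-1)h\rangle$.

Since $e\in\mathcal C_0$, we may subtract from $g$ its conditional expectation given the particle number in $I+rz$ and the exterior. By (F1), the first expression is
$$\prec\|e\|_2\,n\sum_z\mathcal E_{I+rz}(g)^{1/2}\prec n^{-9/2}\,n\,\sqrt{mn}\,m^{-7/2}=n^{-3}m^{-3}.$$

In the second expression, sum by parts in $z$ and move the interval one site at a time. Let $\mathsf A$ integrate over a window $[y,y']$. Up to sign, a single move contributes
$$\langle\mathsf A(\xi_{y'}F),\mathsf A(\xi_{y'}\tilde hg)\rangle-\langle\mathsf A(\xi_yF),\mathsf A(\xi_y\tilde hg)\rangle,$$
where $\tilde h$ is a translate of $h$ supported in $(y,y')$. Add and subtract $\langle\mathsf A(\xi_yF),\mathsf A(\xi_{y'}\tilde hg)\rangle$. Conditional Cauchy–Schwarz bounds the result by
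$$C\|h\|_2\big(\|\nabla_{y,y'}F\|_2\|D_{y'}g\|_2+\|D_yF\|_2\|\nabla_{y,y'}g\|_2\big).$$
By (F1) and (5.3), the sum of these terms is $\prec nm^{-7/2}$. With $n\asymp m^{1/9}$, every contribution is $\prec m^{-10/3}$. ∎

### 5.2. The higher correctors and the current

We check the conditions on $\alpha_n$ in Proposition 4.1. Take a torus of length $\prec m$ which is large compared with all supports, and put $G_k=\sum_z\tau^zg^{(k)}_{\le m}$ on it. The mean of (5.1) vanishes at every density and for every $\epsilon$. Its second and third Taylor coefficients give
$$q^{(2)}_{\le m}+G_1e_m^{(1)}\in\mathcal C_0,\qquad q^{(3)}_{\le m}+G_1e_m^{(2)}+(G_2+\tfrac12G_1^2)e_m^{(1)}\in\mathcal C_0 .\tag{5.4}$$

Since $\|G_1\|_p\prec m$, we get $|\alpha_n(q^{(2)}_{\le m})|\prec m^{n/2-7/2}$. This tends to zero for $n\le6$. Proposition 4.1 therefore applies with $A=10/3$ and $A'=3/2$. It gives
$$\|\omega_m^{(2)}\|_2\prec m^{-11/6},\qquad\|\omega_m^{(2)}\|_p\prec m^{3/2},\qquad\|\omega_m^{(2)}\|_4\prec m^{-1/6},\tag{5.5}$$
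where the last bound follows by interpolation.

Interpolation in (5.2) gives $\|\omega^{(1)}_m\|_6\prec m^{-2}$, and (5.5) shows that $\omega^{(2)}_{\le m}$ is bounded in $L^3$. Hence the increments of $q^{(3)}$ are $\prec m^{-11/6}$ in $L^2$ and $\prec m^{3/2}$ in $L^p$. By (5.4) and $\|G_2\|_p\prec m^{3/2}$, we have $|\alpha_n(q^{(3)}_{\le m})|\prec m^{n/2-7/3}$, which tends to zero for $n\le3$. Proposition 4.1 applies with $A=11/6$ and $A'=-3/2$, and gives
$$\|\omega_m^{(3)}\|_2\prec m^{-1/3},\qquad\|\omega_m^{(3)}\|_p\prec m^{9/2}.\tag{5.6}$$

**Lemma 5.2.** *The function $J$ has the expansion stated in Section 3. Put $u^m=\frac12(a-a^*-c\omega^{(1)}_{\le m})$. For every local $f$, the function $V^m=\sum_{b\in E^0}u^m_b(\mathbf v+df)_b$ satisfies*
$$\alpha_1(V^m)\to r\sqrt\chi\,J',\qquad\alpha_2(V^m)\to r\chi\lambda.$$

*Proof.* We have $\sum_{E^0}u^m_b\equiv-\frac12e_m^{(1)}$. Hence, at every density,
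$$(u^m,df)=\sum_z\langle e_m^{(1)},\tau^zf\rangle .\tag{5.7}$$
The right side is the mean of a function of range $\prec m$ and norm $\prec m^{-7/2}$. By (2.1), $f$ does not affect the limits.

Now take $f=0$. By (5.2) and (2.1), the coefficients $\alpha_n(V^m)$, $n\le2$, converge. For $m\asymp1/|s|$, the mean $\mu_{\rho+s}(V^m)$ differs from the limiting quadratic polynomial in $s$ by $\prec|s|^3$.

On an interval of length $\prec m$, the density of $\mu_{\rho+s}$ with respect to $\mu$ is bounded in $L^2$. So (5.7) and (F2) give $|(u^m,df')|\prec m^{-3}\|df'\|_2$ at density $\rho+s$, for every local $f'$. Thus $(u^m,\mathbf v)$ differs from $(u^m,\omega^*)$ by $\prec m^{-3}$. Finally $(u^m,\omega^*)=rJ(\rho+s)$, because $c\omega^*$ is orthogonal to exact forms. ∎

### 5.3. Construction of the measure

Take dyadic scales $\ell\asymp N^{1/3+0.001}$ and $\ell'\asymp N^{1/20}$. We use
$$\epsilon g^{(1)}_{\le\ell}+\epsilon^2g^{(2)}_{\le\ell}+\epsilon^3g^{(3)}_{\le\ell'},$$
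with two adjustments. From each $g_m^{(k)}$ subtract a constant and a multiple of the average of $\xi$ over its range, so that $\alpha_0=\alpha_1=0$. This does not change $dg_m^{(k)}$. Then truncate it at $N^{0.0001}m^{2-A'}$, with the corresponding $A'$. This is a negligible change.

Let $G$ be the sum of all translates of the resulting terms over the torus. Let $G_B$ be the sum of those terms whose supporting interval meets $B$. Put
$$\psi=e^G/\mu(e^G),\qquad\nu=\psi\mu,\qquad\epsilon_1=N^{-0.498}.$$
The preceding bounds and (F3) give, for intervals $B$,
$$\|G_B\|_\infty\le C\epsilon_1|B|,\qquad\|G_B\|_p\le C_p(\epsilon\sqrt{|B|}+\epsilon_1).\tag{5.8}$$
In particular, if $|B|\prec\ell$, then $\|G_B\|_\infty\le N^{-1/7}$, and the marginal of $\nu$ on $B$ is at most twice that of $\mu$.

Group the terms of $G$ into blocks whose length is comparable to their largest range. The block sums are $1$-dependent, uniformly small, and centered up to negligible errors. Their variances have bounded sum. Hence
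$$\|e^{\pm G_B}\|_p+\|\psi^{\pm1}\|_p\le C_p.\tag{5.9}$$
The central limit theorem for these blocks applies jointly to $G$ and $Y^N_0$. Their covariance tends to zero because $\alpha_1=0$. So under $\nu$ the fluctuation field converges to white noise of variance $\chi$.

**Proposition 5.1.** *There is a flow $\mathcal J$ on the torus with $\operatorname{div}\mathcal J=\mathcal L^*\psi$ and*
$$\sum_b\mu(\mathcal J_b^2/\psi)\prec N^{-2.006}.$$

*Proof.* Set
$$X_b=-\tfrac12\epsilon^3c_b(\omega^{(3)}_{\le\ell}-\omega^{(3)}_{\le\ell'})_b\,(1+e^{\nabla_bG}).$$
Then $\psi X$ is a flow, and by (5.6), $\sum_b\nu(X_b^2)\prec N\epsilon^6\ell'^{-2/3}$. This is within the required bound.

Taylor expansion of (5.1), with (5.2), (5.5) and (5.6), gives
$$\sum_{b\in E^0}(\mathcal V_b-X_b)\equiv\epsilon e^{(1)}_\ell+\epsilon^2e^{(2)}_\ell+\epsilon^3e^{(3)}_\ell+\epsilon^4q^{(4)}+O_{L^2}(\epsilon^4N^{-1/4}).$$
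Here $q^{(4)}$ is a combination, with fixed local coefficients, of powers of $\omega^{(1)}$, their products with $\omega^{(2)}$ or $\omega^{(3)}$, and $(\omega^{(2)})^2$. To bound the higher terms we used $\|\omega^{(2)}_{\le\ell}\|_4\le C$, $\|\epsilon\omega^{(2)}_{\le\ell}\|_p\prec N^{0.0015}$ and $\|\epsilon\omega^{(3)}_{\le\ell'}\|_p\prec N^{-0.275}$.

Replacing $\ell$ by $\ell'$ in $q^{(4)}$ costs $\prec\ell'^{-1/6}$ in $L^2$. We then average this term over $\ell$ translates. By (F3), its fluctuation becomes $\prec\sqrt{\ell'/\ell}$. Thus $\sum_{E^0}(\mathcal V_b-X_b)\equiv v$, where $v$ has range $\prec\ell$ and
$$\|v-\mu(v)\|_2\prec N^{-2.0045}.$$
The largest contribution is $\epsilon\ell^{-9/2}$.

These are identities between local functions. They therefore hold on a torus of length $2n\prec\ell$, provided $n$ is a large multiple of their range. Let $G'$ be the analogue of $G$ on this torus, and identify its sites with $B_n$. Since $e^{G'}\sum_z\tau^zv$ is a divergence there, translation invariance gives
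$$w:=e^{G'}v\in\mathcal C_0.$$
As $\|G'\|_\infty\le N^{-1/7}$, it follows that $|\mu(v)|\le C\|v-\mu(v)\|_2$.

Write $w=\operatorname{div}\theta$ by (F2), and let $B$ contain the support of $\theta$. On the original torus, $\psi e^{-G_B}$ does not depend on the variables in $B$. Hence $\psi e^{-G_B}w$ is the divergence of the flow $\psi e^{-G_B}\theta$. The sum of its translates contributes $\prec N\ell^3\|v\|_2^2\prec N^{-2.006}$ to the required bound.

The remainder $v'=v-e^{-G_B}w$ has range $\prec\ell$ and satisfies $|v'|\le CN^{-1/7}|v|$ pointwise. Moreover $e^G\sum_z\tau^zv'$ is again a divergence on every sufficiently large torus. We can therefore repeat the step. After finitely many repetitions the remainder is $O(N^{-20})$ in $L^8$. Apply (F2) on the whole torus, together with (5.9), to absorb it. ∎

Define modified rates by
$$\tilde c_b=c_b^\epsilon+\mathcal J_b^+/\psi,$$
where $\mathcal J^+$ is the positive part. Since $\nabla_b\mathcal J_b^+=-\mathcal J_b$, the measure $\nu$ is exactly invariant for these rates. Let $\tilde{\mathbb P}$ be the law of this stationary process, accelerated by $N^2$. Let $\mathbb P_\nu$ be the law of the original process started from $\nu$. On $[0,T]$,
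$$H(\tilde{\mathbb P}\mid\mathbb P_\nu)\le CTN^2\sum_b\mu(\mathcal J_b^2/\psi)\longrightarrow0.\tag{5.10}$$
By Pinsker's inequality, the two laws are asymptotically equal in total variation.

## 6. Replacement theorem

Put $\mathcal D(F)=\sum_x\nu((\nabla_{x,x+1}F)^2)$. By (5.8), it is bounded by a constant times the Dirichlet form of the modified process. Define
$$\|V\|_-=\sup\{\nu(VF):\ \nu(F^2)+N^2\mathcal D(F)\le1\}.$$

The Kipnis–Varadhan inequality for stationary chains states that
$$\tilde{\mathbb E}\sup_{t\le T}\Big(\int_0^tV_s(\eta(s))\,ds\Big)^2\le CTA^2\quad\text{if }|\nu(V_sF)|\le AN\mathcal D(F)^{1/2}\text{ for all }s,F.\tag{6.1}$$
It follows from the forward–backward martingale decomposition [KLO, Chapter 2] and needs no reversibility. Consequently, for general $V_s$, the left side is at most $C_T\sup_s\|V_s\|_-^2$.

For a local function $V$ and a smooth $\phi$, write $V[\phi]=\sum_z\phi(rz/N)\tau^zV$. Let $Y(\phi)$ be the fluctuation field of the current configuration in the fixed frame. Put $Z_n=(\xi^{B_n})^2$.

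In this section $\int\phi=0$, so constants contribute negligibly to $V[\phi]$. Estimates are uniform over translates of $\phi$. All local functions have $L^p$ norms at most $N^C$.

**Theorem 6.1.** *Let $V=\sum_iV_i$ be a sum of $O(\log N)$ functions of ranges $m_i\le N^{2/5}$, with $\sum_im_i\|V_i\|_2\le C$. There is a number*
$$u=\sqrt N\Big(\frac{\alpha_1(V)}{r\sqrt\chi}+o(1)\Big),$$
*independent of $\phi$, such that for small $\kappa>0$,*
$$\big\|V[\phi]-uY(\phi)-\alpha_2(V)Z_{\kappa N}[\phi]\big\|_-\le C_\phi|\alpha_2(V)|\sqrt\kappa+o(1).$$

We use two elementary bounds. For $V$ of range $n$, (F3) and (5.9) give
$$\|V[\phi]\|_-\prec\sqrt{Nn}\,\|V-\mu(V)\|_2.\tag{6.2}$$
For $w\in\mathcal C_0$ of range $n$, and $B=B_{n+C}$, the flow $\psi e^{-G_B}\theta$ from (F2) gives
$$\|(e^{-G_B}w)[\phi]\|_-\prec\sqrt{n/N}\;n\|w\|_2.\tag{6.3}$$

### 6.1. Mesoscopic blocks

**Lemma 6.1.** *Theorem 6.1 holds with $Z_L$ in place of $Z_{\kappa N}$ and with error $o(1)$, where $L\asymp N^{0.9}$ is dyadic.*

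*Proof.* Consider one piece $V$ of dyadic range $m$, and call $W=m\|V\|_2$ its weight. Put $V^\circ=V-\alpha_0(V)-\alpha_1(V)\xi^{B_m}$. The linear term contributes $\sqrt N\alpha_1(V)Y(\phi)/(r\sqrt\chi)$, with an $L^2(\nu)$ error $\prec\sqrt{m/N}\,W$.

Write
$$V^\circ=\Pi_LV^\circ+\sum_{m\le n\le L}w_n,\qquad w_m=(1-\Pi_m)V^\circ,\quad w_n=(\Pi_{n/2}-\Pi_n)V^\circ.$$
Each $w_n$ lies in $\mathcal C_0$, and $n\|w_n\|_2\le CW$ by (2.2).

By (6.3), the terms $e^{-G_{B_{n+C}}}w_n$ cost $\prec\sqrt{L/N}\,W$ in total. The remaining terms $(1-e^{-G_{B_{n+C}}})w_n$ have range $\prec n+\ell$. By (5.8), their total weight is
$$\prec\big(\sqrt{L/N}+N^{-1/7}\big)W.\tag{6.4}$$

By (2.2), $\Pi_LV^\circ=\alpha_2(V)Z_L+\text{const}+O_{L^2}((m/L)^{3/2}\|V\|_2)$. By (6.2), the last term costs $\prec N^{-1/5}W$.

It remains to treat the terms in (6.4), whose weight is $\prec N^{-0.05}W$. Apply the same decomposition to them with terminal scale of order $N^{0.99}$. This time bound the entire terminal projection by (6.2), which costs $\prec N^{0.005}$ times the weight. The new remainders have their weight multiplied by $\prec N^{-0.005}$.

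After finitely many repetitions, (6.2) disposes of what is left. The linear terms produced in these repetitions contribute $o(\sqrt N)$ to $u$. ∎

### 6.2. Macroscopic blocks

**Lemma 6.2.** *For $L\le n\le n'\le2n\le N/4$, we can write $(Z_n-Z_{n'})[\phi]=X+R$, where $\nu(R^2)\le N^{-c}$ for some $c>0$ and*
$$|\nu(XF)|\le C\sqrt{n/N}\,(\|\phi\|_{L^2}+o(1))\,N\mathcal D(F)^{1/2}.$$

*Proof.* Put $\Theta=\xi^{B_n}+\xi^{B_{n'}}=\sum_x\beta_x\xi_x$, where $|\beta_x|\le C/n$. Let $\Theta_{xy}$ be its symmetrization under the exchange of $x$ and $y$. Define
$$X_{xy}=e^{-G_{\{x,y\}}}(\xi_x-\xi_y)\Theta_{xy}.$$
The function $\psi X_{xy}$ is odd under this exchange. Thus $\nu(X_{xy}F)=-\frac12\nu(X_{xy}\nabla_{x,y}F)$.

Expand the exchange into $O(n)$ neighboring transpositions, using each bond at most twice. Hölder's inequality and (5.9) give
$$|\nu(X_{xy}F)|\le C\|X_{xy}\|_4\sqrt{n\mathcal D_{B_{n'}}(F)}\le C\mathcal D_{B_{n'}}(F)^{1/2},$$
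where the subscript restricts the sum in $\mathcal D$. Let $X_0$ be the average of $X_{xy}$ over $x\in B_n$ and $y\in B_{n'}$. Cauchy–Schwarz gives the stated bound for $X=X_0[\phi]$.

The difference $Z_n-Z_{n'}-X_0$ equals
$$\Theta\,\operatorname{avg}\big[(1-e^{-G_{\{x,y\}}})(\xi_x-\xi_y)\big]+\tfrac12\operatorname{avg}\big[e^{-G_{\{x,y\}}}(\beta_x-\beta_y)(\xi_x-\xi_y)^2\big].$$
Outside a fraction $\prec\ell/n$ of the pairs, $G_{\{x,y\}}=G_{\{x\}}+G_{\{y\}}$ and the two summands have disjoint supports. By periodicity, antisymmetry and (F3), the first average is $\prec\epsilon_1\sqrt{\ell/n}$ in $L^p$. The second is a constant plus $O(n^{-3/2}+\epsilon_1/n)$ in $L^p$. The claim on $R$ now follows from (F3) and (5.9). ∎

Summing Lemma 6.2 over dyadic scales and applying Lemma 6.1 proves Theorem 6.1.

## 7. The proof of Theorem 3.1

Work first under $\tilde{\mathbb P}$. Let $\mathcal L_s$ and $\mathcal L_a$ be the symmetric and antisymmetric parts of the modified generator in $L^2(\nu)$.

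Fix $\delta>0$ and take $f,U,\zeta$ from Lemma 8.3. For smooth $\phi$ put
$$F=Y(\phi)+N^{-3/2}f[\phi'].$$
For $b\in\tau^zE^0$, Taylor's formula gives
$$\nabla_bF=N^{-3/2}\Big(\phi'(rz/N)(\mathbf v+df)_b+N^{-1}\phi''(rz/N)k_b+O(N^{-2})\Big),\tag{7.1}$$
where $k$ is a fixed periodic family of local functions.

### 7.1. The symmetric part

We have $\nu(F'\mathcal L_sF)=-\frac12\sum_b\nu(\tilde c_b\nabla_bF\nabla_bF')$. Let $B$ be an interval containing the support of $U$. By (7.1) and Lemma 8.3, we may replace $N^2\tilde c\nabla F$ by $\sqrt N\,(e^{-G_B}U)[\phi']$, at a cost $C_\phi\delta+o(1)$ in $\|\cdot\|_-$. Thus $N^2\mathcal L_sF$ is approximated by
$$D\sqrt N\big(e^{-G_B}(\zeta-\tau\zeta)\big)[\phi']=DY(\phi'')+DV'[\phi']+o(1),\tag{7.2}$$
where $V'=\epsilon^{-1}(e^{-G_B}-1)(\zeta-\tau\zeta)$.

Theorem 6.1 applies to $V'$. Indeed, its part linear in $g^{(1)}_m$ has weight $\prec m^{-1/2}$. The parts linear in $g^{(2)}$ and $g^{(3)}$, and the nonlinear remainder, have total weight $o(1)$. Translation invariance gives $G_B(\zeta-\tau\zeta)\in\mathcal C_0$, so $\alpha_2(V')\to0$. Hence $V'[\phi']=u'Y(\phi')+o(1)$ in $\|\cdot\|_-$.

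To see that $u'\to0$, pair (7.2) with $Y(\phi')$ in $L^2(\nu)$. Written as a flow paired with a gradient, the left side converges to a multiple of $\int\phi'\phi''=0$. The first term on the right also tends to zero. Therefore $u'\to0$, and
$$\|N^2\mathcal L_sF-DY(\phi'')\|_-\le C_\phi\delta+o(1).\tag{7.3}$$

### 7.2. The antisymmetric part

By construction,
$$\mathcal L_aF=\frac12\sum_b(\mathcal J_b/\psi-\mathcal V_b)\nabla_bF.$$
By Proposition 5.1, the terms with $\mathcal J$ contribute $o(1)$ to $N^2\mathcal L_aF$ in $L^2(\nu)$. The terms with $k$ in (7.1) contribute $o(1)$ by (F3), since $\int\phi''=0$. Hence $N^2\mathcal L_aF=V[\phi']+o(1)$, where
$$V=-\frac1{2\epsilon}\sum_{b\in E^0}\mathcal V_b(\mathbf v+df)_b=V^\ell+O_{L^2}(\epsilon).$$
Here $V^\ell$ is the function of Lemma 5.2. Its increments have weight $\prec m^{-2}$, and the error has weight $\prec\epsilon\ell$. Theorem 6.1 and Lemma 5.2 give $v_N=\sqrt N(J'+o(1))$ such that
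$$\big\|N^2\mathcal L_aF-v_NY(\phi')-\lambda r\chi Z_{\kappa N}[\phi']\big\|_-\le C_\phi\sqrt\kappa+o(1).\tag{7.4}$$

All errors are controlled by finitely many derivatives of $\phi$. Let $\delta=\delta_N\to0$ so slowly that the terms $o(1)$ still vanish. This fixes $v_N$.

### 7.3. Passage to the limit

Use the test function $\phi(\cdot-v_Nt)$ in $F$. The time derivative of $Y(\phi)$ cancels the term $v_NY(\phi')$ in (7.4). The corrector $N^{-3/2}f[\phi']$ vanishes uniformly, and its time derivative vanishes in $L^2(\nu)$ by (F3).

Apply Dynkin's formula to the process and to its time reversal, whose generator is $N^2(\mathcal L_s-\mathcal L_a)$. By (7.1), the jumps of both martingales vanish and their brackets converge to $2\sigma t\|\phi'\|_{L^2}^2$. By (6.1), (7.3) and (7.4),
$$Y^N_t(\phi)-Y^N_0(\phi)=D\int_0^tY_s^N(\phi'')\,ds+\lambda\mathcal A^{\kappa,N}_t(\phi)+M_t^N(\phi)+\text{error}.$$
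Here $\mathcal A^{\kappa,N}$ is the functional (9.1) evaluated on $Y^N$. The supremum of the error is at most $C_\phi\sqrt\kappa+o(1)$ in $L^2$. The reversed process satisfies the same relation with $-\lambda$.

For fixed $\kappa$, the integrands are bounded in $L^2$, so the integral terms are tight. The martingales converge by the martingale central limit theorem. Letting $\kappa\to0$ and using Mitoma's criterion, we conclude that $Y^N$ is tight with continuous limit points.

Every limit point has white noise marginals by Section 5.3. The functionals $\mathcal A^{\kappa,N}$ pass to the limit: approximate the kernel in (9.1) by smooth functions and use (5.9). Lemma 6.2 and (6.1) give the energy estimate (9.2). The two relations above give the two martingale properties. Hence every limit point is a stationary energy solution. By Theorem 9.1 it is the Cole–Hopf solution, and by (5.10) the same limit holds under $\mathbb P_\nu$.

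Finally, let $\mu^N$ be the given initial laws. The entropy inequality and (5.9) show that $f_N=d\mu^N/d\nu$ is uniformly integrable under $\nu$. Include $f_N(\eta(0))$ in the joint limit. The limiting martingale is Brownian in a filtration containing this variable and $Y_0$, so it is independent of both. Weighting by $f_N$ therefore changes only the law of the initial condition. Since $Y$ is a measurable function of $Y_0$ and the martingale, this proves Theorem 3.1. ∎

## 8. Appendix A: the reversible dynamics

Fix $R\in r\mathbb N$ larger than the diameter of the support of every $S_b=c_b\nabla_b$. Put $\mathsf E_k=E_{kR}$ and $\mathsf E_{-1}=0$.

### 8.1. Localization and compactness

**Lemma 8.1.** *For $t\le s^2$, $s\ge1$ and $L\ge\ell$,*
$$\|(1-E_L)P_tE_\ell\|_{L^p\to L^p}\le Ce^{-c_p(L-\ell)/s}.$$

*Proof.* By interpolation with $L^\infty$, it suffices to take $p=2$. Let $\mathsf W=\sum_k\beta_k(\mathsf E_k-\mathsf E_{k-1})$. Here $\beta_k=1$ until $kR$ reaches $\ell$, then grows by the factor $e^{1/s}$ per step, and is constant once $kR$ reaches $L$.

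Each $S_b$ commutes with all the $\mathsf E_k$ except at most one, say $k=k(b)$. Put $f_b=(\mathsf E_{k+1}-\mathsf E_{k-1})f$. The operator $\mathsf W-(\beta_{k+1}-\beta_k)(\mathsf E_{k+1}-\mathsf E_k)$ is positive and commutes with $S_b$. Hence
$$\langle-S_bf,\mathsf Wf\rangle\ge\beta_k\langle-S_bf_b,f_b\rangle-Cs^{-1}\beta_k\|S_bf_b\|_2\|f_b\|_2\ge-Cs^{-2}\beta_k\|f_b\|_2^2.$$
Summing over $b$ gives $\frac d{dt}\langle P_tf,\mathsf WP_tf\rangle\le Cs^{-2}\langle P_tf,\mathsf WP_tf\rangle$. Gronwall's inequality proves the claim. ∎

**Lemma 8.2.** *If $\|F\|_2^2+L^2\mathcal E_{B_{2L}}(F)\le1$, then $\sum_x\|D_xE_LF\|_2^2\le C$. Moreover, $E_LF$ is within $C(n^{-1/2}+k^{-1})$ in $L^2$ of a polynomial of degree at most $n$ in the particle numbers of $k$ nearly equal subintervals of $B_L$.*

*Proof.* For $x\in B_L$ and $y\in B_{2L}\setminus B_L$, write $\xi_x=(\xi_x-\xi_y)+\xi_y$. This gives
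$$\|D_xE_LF\|_2\le C\|\nabla_{x,y}F\|_2+\|E_L(\xi_yF)\|_2.$$
Average the square over $y$ and sum over $x$. Use (F1) for the first term and Bessel's inequality for the second.

The resulting bound gives $\|(1-Q_n)E_LF\|_2^2\le C/n$. Conditioning on the $k$ particle numbers commutes with $Q_n$. It costs at most $C/k$ in $L^2$, by the spectral gap and tensorization. ∎

### 8.2. Closed forms

Put $\zeta=r^{-1}\sum_{x=0}^{r-1}\eta_x$. A flow is *local* if it has finitely many nonzero components, all local functions. Its periodization is $\bar U=\sum_z\tau^zU$.

**Lemma 8.3.** *For every $\delta>0$ there are a local function $f$ and a local flow $U$ such that*
$$\operatorname{div}U=D(\zeta-\tau\zeta),\qquad\|\mathbf v+df-\omega^*\|_2+\|c(\mathbf v+df)-\bar U\|_2\le\delta.$$

*Proof.* Call a form *closed* if it is orthogonal to the periodizations of all divergence-free local flows. We claim that closed forms lie in $\mathbb R\mathbf v+\overline{\{df\}}$.

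Let $\omega$ be closed. By finite-dimensional linear algebra, $E_{3L}\omega$ is the gradient of a function $F$ on the edges inside $B_{3L}$. Put $F'=(E_{2L}-\Pi_{2L})F$. Inside $B_{2L}$ we have $\nabla_{x,x+1}F'=E_{2L}\omega'_x$, for a fixed periodic family $\omega'_x\in L^2$. By (F1),
$$\|F'\|_2^2+L^2\mathcal E_{B_{2L}}(F')\le CL^3.$$

Subtract a multiple of $\mathbf v$ from $\omega$ so that the degree-one coefficients of $F'$ are periodic. They are then bounded.

For fixed $n\ge2$, the degree $n$ coefficients of $\omega'_x$ are square summable and supported on sets meeting $\{x,x+1\}$. Their $\ell^1$ norm inside $B_{2L}$ is therefore $o(L^{(n-1)/2})$. The $\ell^1$ Poincaré inequality on $n$-subsets of an interval gives
$$\sum_{|A|=n}|\hat F'(A)|=o(L^{(n+3)/2}).$$
Thus $L^{-3/2}F'$ is asymptotically orthogonal to every fixed polynomial in normalized block sums. Lemma 8.2 gives $\|E_LF'\|_2=o(L^{3/2})$.

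Take $L=KR$ and $g=K^{-1}\sum_{k<K}\mathsf E_kF'$. In $dg$, the edges inside the boxes contribute $(L/r)\omega+o(L)$. The edges crossing their boundaries contribute at most
$$C+CK^{-1}\sum_{k<K}\|(\mathsf E_{k+1}-\mathsf E_k)F'\|_2\le C+CK^{-1/2}\|E_LF'\|_2=o(L).$$
Hence $(r/L)\,dg\to\omega$, which proves the claim.

By (F2), choose a local flow $j$ with divergence $\zeta-\tau\zeta$. Then $(\bar j,df)=0$ and $(\bar j,\mathbf v)=2r\chi$. In particular $\omega^*\ne0$. Since $(c\omega^*,\mathbf v)=2r\sigma$, the form $c\omega^*-D\bar j$ is orthogonal to every closed form. It is therefore a limit of periodized divergence-free local flows. ∎

### 8.3. Homogenization

Let $\mathsf N$ be a white noise on $\mathbb R$. Define an isometry $\iota=\iota_\ell:L^2(\mu)\to L^2(\mathsf N)$ by
$$\iota\prod_{x\in A}\xi_x=\prod_{x\in A}\mathsf N\big(\sqrt\ell\,1_{[x/\ell,(x+1)/\ell)}\big).$$
It preserves degree. Let $\bar P_t$ act on each chaos kernel by $e^{tD\Delta}$.

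**Lemma 8.4.** *For fixed $t>0$ and $K\in\mathbb N$, as $\ell\to\infty$, we have $\iota P_{t\ell^2}\iota^*\to\bar P_t$ strongly, and*
$$\|(\iota P_{t\ell^2}-\bar P_t\iota)E_{K\ell}\|_{L^2\to L^2}\to0.$$

*Proof.* The strong convergence is the classical equilibrium fluctuation argument [F], which we recall. Let $\phi$ be a Schwartz function and $\phi_s=e^{(t-s)D\Delta}\phi$. Form $F$ as in Section 7, on $\mathbb Z$, with $\ell$ in place of $N$ and test function $\phi_s$.

By Lemma 8.3, $\ell^2SF-DY(\phi_s'')$ is the divergence of a flow of norm $O(\delta\ell)$, plus $o(1)$ in $L^2$. The Kipnis–Varadhan inequality shows that $Y_t(\phi)-Y_0(\phi_0)$ is within $O(\delta)+o(1)$ of a martingale. This martingale has vanishing jumps, and its limiting bracket is $2\sigma\int_0^t\|\phi_s'\|_{L^2}^2ds+O(\delta)$. Hence
$$P_{t\ell^2}e^{iY(\phi)}-\exp\Big(iY(\phi_0)-\sigma\int_0^t\|\phi_s'\|_{L^2}^2ds\Big)\to0\quad\text{in }L^2.$$
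This is the formula for $\bar P_t$ on exponentials, whose span is dense.

Now put $T_\ell=\iota P_{t\ell^2}E_{K\ell}\iota^*$. Both $T_\ell$ and $T_\ell^*$ converge strongly. Since $\mathcal E(P_{t\ell^2}f)\le\|f\|_2^2/(t\ell^2)$, Lemma 8.2 shows that $T_\ell^*f_\ell$ is precompact for every bounded sequence $f_\ell$.

If $f_\ell\to0$ weakly, it follows that $\|T_\ell f_\ell\|_2^2=\langle f_\ell,T_\ell^*T_\ell f_\ell\rangle\to0$. The limit of $T_\ell$ is compact, being the second quantization of a compact strict contraction. So $T_\ell$ converges in norm. ∎

## 9. Appendix B: the uniqueness result

For $j_\kappa=(2\kappa)^{-1}1_{[-\kappa,\kappa]}$, put
$$\mathcal A_t^\kappa(\phi)=\int_0^t\!\!\int_{\mathbb T}Y_s\big(j_\kappa(\cdot-y)\big)^2\phi'(y)\,dy\,ds.\tag{9.1}$$
A continuous $\mathcal D'(\mathbb T)$-valued process is a *stationary energy solution* of (3.1) if the following four conditions hold.

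1. Each $Y_t$ is a white noise of variance $\chi$.

2. For $\kappa'<\kappa$ and $s<t$,
$$\mathbb E\Big[\big((\mathcal A^\kappa-\mathcal A^{\kappa'})_t(\phi)-(\mathcal A^\kappa-\mathcal A^{\kappa'})_s(\phi)\big)^2\Big]\le C\kappa(t-s)\|\phi'\|_{L^2}^2.\tag{9.2}$$
Let $\mathcal A$ denote the limit as $\kappa\to0$.

3. The process $M_t(\phi)=Y_t(\phi)-Y_0(\phi)-D\int_0^tY_s(\phi'')\,ds-\lambda\mathcal A_t(\phi)$ is a continuous martingale with bracket $2\sigma t\|\phi'\|_{L^2}^2$.

4. The process $Y_{T-t}$ satisfies condition 3 with $-\lambda$ in place of $\lambda$.

**Theorem 9.1** (Gubinelli–Perkowski [GP]). *A stationary energy solution is the Cole–Hopf solution with initial condition $Y_0$ driven by $M$. In particular, it is a fixed measurable function of $(Y_0,M)$.*

On the torus the spatial mean of $Y$ is conserved, and a Galilean shift reduces to mean zero. For $\lambda=0$ the solution is understood as the Ornstein–Uhlenbeck process.
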